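\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\MCS}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\aug}{\epsilon}
\newcommand{\df}{\partial}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\LCH}{LCH}

\begin{document}

\title[Augmentations, MCSs, and Generating Families]{Equivalence Classes of Augmentations, Morse Complex Sequences, and Generating Families}
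\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Henry and Rutherford proved that, over $\Z/2$, equivalence classes of Morse complex sequences of a Legendrian knot correspond bijectively to homotopy classes of augmentations. We prove this for Legendrian links, with coefficients in any differential graded algebra. We then lift the Chekanov-Eliashberg algebra of a knot with rotation number $0$ to a ring spectrum that is a Legendrian isotopy invariant. Using a theorem of Courte and Shende, we show that homotopy classes of its augmentations to the sphere spectrum correspond bijectively to equivalence classes of generating families. As a corollary, each integer augmentation comes from at most finitely many classes of generating families, and from exactly one if its linearized contact homology vanishes in negative degrees.
\end{abstract}

\maketitle

\section{Introduction}
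\label{s:intro}

A Legendrian knot $\Lambda$ in standard contact $\R^3$ can be studied by counting holomorphic disks, which yields the Chekanov-Eliashberg differential graded algebra (DGA) \cite{Che}. It can also be studied by presenting its front as the locus of critical values of a generating family. The DGA has an augmentation to $\Z/2$ exactly when a linear at infinity generating family exists; see \cite{FR} and the references there. Henry and Rutherford \cite{HR} raised the question of whether this equivalence comes from a bijection between suitable classes of the two kinds of objects.

They obtained such a bijection after replacing generating families by Morse complex sequences (MCSs). An MCS, a notion due to Pushkar and developed by Henry \cite{Hen}, records the Morse complexes and handleslides that a family of functions would have. Henry constructed a surjection from MCS classes to homotopy classes of augmentations, and the main theorem of \cite{HR} is that it is injective. Both results concern knots and $\Z/2$ coefficients.

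Pan and Rutherford \cite{PR}, building on \cite{RS}, extended the bijection to links in $J^1S^1$ and to surfaces, again over $\Z/2$. Over a field, the augmentation category is equivalent to a category of Morse complexes and to a category of sheaves \cite{NRSSZ}. MCSs are compared with weaves and sheaves in \cite{ACHLLW}. Our first theorem removes the restriction on coefficients.

\begin{theorem}
\label{t:MCS}
Let $D$ be a generic front diagram of a Legendrian link in $\R^3$, with a Maslov potential. Let $B$ be any unital DGA, with an invertible cycle of degree $0$ chosen for each base point. There is a bijection, natural in $B$, between equivalence classes of Morse complex sequences on $D$ over $B$ and homotopy classes of augmentations $\alg(D)\to B$ of the Chekanov-Eliashberg DGA.
\end{theorem}

The theorem of \cite{HR} is the case of a knot and $B=\Z/2$. Theorem~\ref{t:MCS} covers every ring, commutative or not, and so representations of every rank. The generality also shortens the proof: a homotopy is an augmentation to another DGA, so homotopies require no separate disk count.

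Our second theorem concerns generating families themselves. Shende \cite{She} associated sheaves to generating families. Courte and Shende \cite{CS} recently reduced the classification of generating families to that of sheaves of spectra, leaving the classification of the sheaves as a separate problem. We show that for knots these sheaves are the augmentations of a lift of $\alg(D)$ to the sphere spectrum $\Sph$. This answers the question of Henry and Rutherford, with generating families taken in the tame class of \cite{CS}, which contains those that are linear at infinity.

\begin{theorem}
\label{t:GF}
Let $D$ be a generic front diagram of a Legendrian knot $\Lambda$ with rotation number $0$. There is an associative ring spectrum $\alg^{\Sph}(D)$, built from $\Sph[t^{\pm1}]$ by attaching one cell of dimension $|q|$ for each generator $q$ of $\alg(D)$, with the following properties.
\begin{enumerate}
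\item $\Z\otimes\alg^{\Sph}(D)$ is equivalent to the Chekanov-Eliashberg DGA $\alg(D)$.
\item Up to equivalence, $\alg^{\Sph}(D)$ is a Legendrian isotopy invariant.
\item Equivalence classes of generating families for $\Lambda$ are in bijection with homotopy classes of ring maps $\alg^{\Sph}(D)\to\Sph$.
\end{enumerate}
\end{theorem}

Part (3) relies on the main theorem of the preprint \cite{CS}. Theorem~\ref{t:MCS} and parts (1) and (2) do not.

Theorem~\ref{t:GF} lets us count generating families by linearized contact homology. Corollary~\ref{c:count} bounds the number of classes that induce a given integer augmentation and gives a criterion for one to exist. Corollary~\ref{c:unique} gives a criterion for there to be exactly one. In particular, if no crossing has negative degree, then classes of generating families, classes of integer MCSs, and integer augmentations all correspond bijectively. For comparison, \cite[Theorem 2]{CS} lifts sheaves from $\Z$ to $\Sph$ when all Reeb chords have degree at most $1$. It gives uniqueness when all have degree at most $0$, which never happens for a knot with an augmentation \cite{Sab}.

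Several ingredients come from earlier work. A-form MCSs and the idea of sweeping handleslides to the right are from \cite{Hen,HR,HR2}. The recursion for half-disks appears in various forms in \cite{Siv,HR,HR2,NRSSZ}. The description of sheaves by diagrams, and their behavior under Reidemeister moves, follow \cite{STZ}. At the chain level, the relation between sheaves and modules over $\alg(D)$ is also known through Floer theory \cite{EL,GPS}. Tanaka and Traynor \cite{TT} lifted generating family homology to spectra and asked for a similar lift of linearized contact homology. We recall that Lipshitz, Ng, and Sarkar have announced a stable homotopy refinement of Legendrian contact homology; we have not seen a written account and make no comparison with it.

Section~\ref{s:background} sets up augmentations, MCSs, and generating families in the generality we need. Section~\ref{s:results} proves the two theorems and then their corollaries.

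\section{Background}
\label{s:background}

Let $\Lambda$ be an oriented Legendrian link in $(\R^3,\ker(dz-y\,dx))$. Its \textbf{front diagram} $D$ is its image in the $xz$-plane. We call $D$ \textbf{generic} if its only singularities are crossings and cusps, and these have distinct $x$-coordinates. Number the singularities $1,\dots,N$ from left to right, and let $x_m$ lie just to the right of the $m$-th. Over a nonsingular value of $x$ the strands are numbered from top to bottom. Whenever a singularity is under discussion, $k$ and $k+1$ denote the two strands that meet there.

Fix an even integer $\rho\geq0$; all gradings take values in $\Z/\rho$. Fix also a \textbf{Maslov potential} $\mu$. This is a $\Z/\rho$-valued function on $\Lambda$ that is locally constant away from the cusps, is even on strands oriented to the right, and satisfies $\mu(k)=\mu(k+1)+1$ at each cusp. (In characteristic $2$ there are no signs, and Theorem~\ref{t:MCS} holds for odd $\rho$ with the same proof.)

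\subsection{Chekanov-Eliashberg Algebra}

The \textbf{generators} of $D$ are its crossings and right cusps. A generator $q$ has degree $|q|=\mu(k)-\mu(k+1)$, with strands numbered just to the left of $q$. Choose some right cusps $c$ to carry base points, and let $T$ be the free group on corresponding symbols $t_c$ of degree $0$. Put $t_c=1$ at the other right cusps. The algebra $\alg(D)$ is the free product of $\Z[T]$ with the free algebra on the generators.

The differential is computed in Ng's resolution of $D$ \cite{Ng}. There each left cusp is smoothed, and each right cusp becomes a crossing followed by a small loop, which holds the base point if there is one. The left and right quadrants at a crossing are positive and the other two are negative. We set $\df t_c=0$, and $\df q$ is a sum over immersed disks with convex corners, one positive corner at $q$, and all other corners negative.

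A disk contributes the word read counterclockwise from $q$. This word lists the negative corners, together with $t_c$ or $t_c^{-1}$ whenever the boundary runs around the loop at $c$ counterclockwise or clockwise. Each corner in the bottom or right quadrant of an even crossing contributes a sign $-1$. This is the sign rule of \cite[Section 2]{NRSSZ}, with a particular choice of side of each understrand. By \cite[Section 2]{Ng}, the interior of the loop at $c$ contributes $t_c$ to $\df c$. On every other disk, the positive corner is a left quadrant and is the only local maximum of $x$.

A \textbf{coefficient algebra} is a unital DGA $(B,\df)$ with a DGA map $\Z[T]\to B$. Morphisms of coefficient algebras preserve the elements $t_c$. An \textbf{augmentation} is a morphism $\aug:\alg(D)\to B$. A \textbf{homotopy} from $\aug$ to $\aug'$ is an additive map $H:\alg(D)\to B$ of degree $1$ that vanishes on $\Z[T]$ and satisfies
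\[
\aug-\aug'=\df H+H\df,\qquad H(uv)=H(u)\aug'(v)+(-1)^{|u|}\aug(u)H(v).
\]

We use the standard \textbf{path algebra} $PB$. Its elements of degree $n$ are the triples $(b,h,b')\in B_n\oplus B_{n+1}\oplus B_n$, and
\begin{align*}
(b_1,h_1,b_1')(b_2,h_2,b_2')&=\bigl(b_1b_2,\ h_1b_2'+(-1)^{|b_1|}b_1h_2,\ b_1'b_2'\bigr),\\
\df(b,h,b')&=(\df b,\ b-b'-\df h,\ \df b').
\end{align*}
The DGA map $\iota(b)=(b,0,b)$ makes $PB$ a coefficient algebra. The projections $\ev_0,\ev_1:PB\to B$ to the first and last entries are morphisms. Comparing the formulas shows that $H$ is a homotopy from $\aug$ to $\aug'$ if and only if $(\aug,H,\aug')$ is an augmentation to $PB$.

\subsection{Morse Complex Sequences}

Suppose $D$ has $n$ strands over $x$. A \textbf{Morse complex} at $x$ is a free graded left $B$-module with basis $e_1,\dots,e_n$, where $|e_i|=\mu(i)$, together with an additive map $d$ of degree $-1$ such that
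\[
d^2=0,\qquad d(bv)=(\df b)v+(-1)^{|b|}b\,dv,\qquad de_i=\sum_{j>i}a_{ij}e_j.
\]
Two Morse complexes with the same matrix $(a_{ij})$ are identified.

A \textbf{handleslide} $h_{ij}(b)$ is a vertical segment joining strands $i<j$, labeled by an element $b\in B$ of degree $\mu(i)-\mu(j)$. A handleslide labeled $0$ is regarded as absent. We also write $h_{ij}(b)$ for the matrix $1+bE_{ij}$, which acts on the column $e$ of basis vectors. Every unitriangular matrix $g$ with entries of these degrees is the product of the matrices $h_{ij}(g_{ij})$, written in order of decreasing $i$.

\begin{definition}
\label{d:MCS}
A \textbf{Morse complex sequence} over $B$ is a finite set of handleslides on $D$, at distinct nonsingular values of $x$, for which the following procedure succeeds. Start on the far left with the zero complex and move to the right.
\begin{enumerate}
\item[(a)] At a handleslide $h_{ij}(b)$, keep the module and $d$, and replace the basis vector $e_i$ by $e_i+be_j$.
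\item[(b)] At a left cusp, add a direct summand with basis $e_k,e_{k+1}$ and $de_k=e_{k+1}$.
\item[(c)] At a crossing, require $a_{k,k+1}=0$, and interchange $e_k$ and $e_{k+1}$.
\item[(d)] At a right cusp $c$, require $a_{k,k+1}=-t_c$, and divide by the span of $e_k$ and $de_k$. The new basis consists of the images of the $e_i$ with $i\neq k,k+1$.
\end{enumerate}
\end{definition}

On a Morse complex, consider maps $K$ of degree $1$ such that $K(bv)=(-1)^{|b|}bK(v)$ and $K(e_i)$ lies in the span of the $e_j$ with $j>i$. For such $K$ put
\[
[d,K]=dK+Kd,\qquad \varphi_K=1+[d,K].
\]
Then $\varphi_K$ is a unitriangular $B$-linear automorphism commuting with $d$.

\begin{definition}
\label{d:moves}
Two MCSs are \textbf{equivalent}, written $\MCS\simeq\MCS'$, if they are related by a sequence of the following \textbf{moves}.
\begin{enumerate}
\item[(M1)] Replace the handleslides between two consecutive singularities by others that give the same total change of basis.
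\item[(M2)] Insert $h_{ij}(b)$ just left of a singularity, and a handleslide labeled $-b$ on the same two strands just right of it. At a crossing we require $(i,j)\neq(k,k+1)$. At a right cusp we require $i,j\notin\{k,k+1\}$.
\item[(M3)] Insert $h_{ik}(b)$ or $h_{k+1,j}(b)$ just left of a right cusp.
\item[(M4)] Insert handleslides that change the basis $e$ to $\varphi_K(e)$, for some $K$.
\end{enumerate}
\end{definition}

Working modulo the span of $e_{k+2},\dots,e_n$, one sees that a unitriangular change of basis $e'=ge$ gives
\begin{equation}
\label{e:super}
a'_{k,k+1}=a_{k,k+1}+\df g_{k,k+1}.
\end{equation}
So (M2) and (M3) preserve the requirement at the singularity. They also leave the complexes further to the right unchanged. In (M4) the bases $e$ and $\varphi_K(e)$ give the same matrix for $d$. Hence each move can be applied to any MCS, with any value of its parameter $b$ or $K$, and the result is an MCS.

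Modulo (M1), an MCS is a tuple $(g_1,\dots,g_{N-1})$, where $g_m$ carries the first basis after the $m$-th singularity to the last basis before the next one. We identify it with this tuple. Wherever (M4) is made between these two singularities, its effect is to replace the last basis $e$ by $\varphi_K(e)$. On tuples, each of (M2)--(M4) is undone by a move of the same type, with parameter $-b$ or $-\varphi_K^{-1}K$. Morphisms of coefficient algebras carry MCSs to MCSs and moves to moves.

\begin{proposition}
\label{p:agree}
For a knot, with $\rho=0$ and $B=\Z/2$, these equivalence classes are the MCS classes of \cite{Hen,HR}.
\end{proposition}

\begin{proof}
Definition~\ref{d:MCS} gives the MCSs with simple left cusps, and these suffice by \cite[Proposition 3.17]{Hen}. We use the numbering of moves in \cite{HR}. Moves (1)--(6) are the usual relations among elementary matrices. They bring any product into the ordered form above, so they generate (M1). Given (M1), moves (7)--(9), (11), and (12) amount to (M2), and move (10) is (M3). Move (13) is the case of (M4) in which $K$ has a single nonzero entry.

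It remains to write any $\varphi_K$ as a product of these special ones. Suppose $K$ is supported on the entries with $j-i\geq r$. Write $K$ as a sum of maps $K_\alpha$ with one entry each, and let $\psi=\prod_\alpha\varphi_{K_\alpha}$. If $z$ has degree $0$ and commutes with $d$, then $z[d,K]=[d,zK]$. Expanding the product therefore gives $\psi=\varphi_K+[d,K']$, with $K'$ supported on $j-i>r$. Thus $\varphi_K=\psi\,\varphi_{-\psi^{-1}K'}$, and descending induction on $r$ finishes the proof.
\end{proof}

An MCS is in \textbf{A-form} if it consists of one handleslide $h_{k,k+1}(-b_q)$ just left of each generator $q$, where $b_q$ may be $0$.

\subsection{Generating Families}
\label{ss:GF}

Here $\Lambda$ is a knot with rotation number $0$, and $\rho=0$. We follow the conventions of \cite[Section 2]{CS}. A function $f:\R\times\R^n\to\R$ is \textbf{tame} if there is a smooth function $a(x)>0$ such that $(x,v)\mapsto(x,f(x,v))$ is a fibration over $\{|z|\geq a(x)\}$, and is a fibration over $\{|z|\leq a(x)\}$ outside a closed set that is proper over $\R$. A \textbf{generating family} for $\Lambda$ is a tame $f$ such that $\df_vf$ is transverse to $0$ and $(x,\df_xf,f)$ embeds $\{\df_vf=0\}$ onto $\Lambda$.

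By adding a quadratic form in new variables, we always arrange that $n$ is even and that the fiberwise Morse index is $\mu+n/2$. \textbf{Equivalence} is generated by fiber-preserving diffeomorphisms and by adding the form $v'v''$ in two new variables.

Ring spectra are associative, and diagrams, pushouts, and fibers are taken in the $\infty$-categorical sense. We regard DGAs and their modules as $\Z$-algebra spectra and module spectra \cite[Proposition 7.1.4.6 and Theorem 4.3.3.17]{Lur}.

The front divides the plane into crossings, cusps, \textbf{arcs}, and \textbf{regions}. For a ring spectrum $R$, consider sheaves of left $R$-modules that are locally constant on these strata, and whose stalk at each point of $D$ maps by an equivalence to the region directly below. On an open set in which all regions are contractible, the exit path description of constructible sheaves \cite[Appendix A]{Lur} identifies such a sheaf with the following data; compare \cite[Section 3]{STZ}:
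\begin{itemize}
\item a module for each region and an upward map across each arc;
\item at each crossing, a homotopy making the square of four maps commute;
\item at each cusp, a homotopy from the composite of the two maps to the identity.
\end{itemize}
Let $\Sh(D;R)$ consist of those sheaves that vanish on the unbounded region and whose squares at crossings are pushouts. The \textbf{jump} across an arc is the cofiber of its map.

Up to the direction of the $z$-axis, these conditions describe the compactly supported sheaves with microsupport on $\Lambda$. This is \cite[Theorem 3.12]{STZ}; see \cite{JT} for spectral coefficients. A sheaf is \textbf{simple} if its jumps are shifts of $\Sph$.

\begin{theorem}[{Courte and Shende \cite[Theorem 1 and Section 2]{CS}}]
\label{t:CS}
Let $\Lambda$ be a closed Legendrian submanifold of a $1$-jet space. Let $\gamma:\Lambda\to U/O\simeq B(\Z\times BO)$ be its stable Gauss map, and let $J:B(\Z\times BO)\to B(\Z\times BG)$ be the delooped $J$-homomorphism. There is a homotopy pullback square of spaces
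\[
\begin{array}{ccc}
\{\text{generating families for }\Lambda\}&\longrightarrow&\{\text{simple sheaves of spectra on }\Lambda\}\\
\downarrow&&\downarrow\\
\{\text{null-homotopies of }\gamma\}&\longrightarrow&\{\text{null-homotopies of }J\gamma\}.
\end{array}
\]
The components of the upper left space are the equivalence classes of generating families, with all Maslov potentials allowed. The sheaves are microsupported on $\Lambda$ and vanish for $z\ll0$. The sheaf of $f$ records the stable cohomotopy of the pairs $(\{f_x\leq z\},\{f_x\ll0\})$, shifted by $n/2$.
\end{theorem}

For knots, their theorem has the following direct consequence.

\begin{proposition}
\label{p:CS}
Equivalence classes of generating families for $\Lambda$ are in bijection with isomorphism classes of objects of $\Sh(D;\Sph)$ whose jump across each arc is equivalent to $\Sigma^{\mu}\Sph$.
\end{proposition}

\begin{proof}
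The rotation number is $0$, so $\gamma$ is null-homotopic and the bottom map is $\Map(S^1,\Z\times BO)\to\Map(S^1,\Z\times BG)$. The map $BO\to BG$ is an isomorphism on $\pi_1$ and $\pi_2$, so its fiber $G/O$ is simply connected. Each fiber of the bottom map is the space of sections of a fibration over $S^1$ with fiber $G/O$, and is therefore nonempty and connected. Hence the top map is bijective on components.

The sheaves in Theorem~\ref{t:CS} are diagrams of finite spectra with downward maps. Spanier-Whitehead duality turns them into diagrams with upward maps. After dualizing, a critical point of index $\mu+n/2$ produces the jump $\Sigma^\mu\Sph$.
\end{proof}

\section{The Main Results}
\label{s:results}

\subsection{Coefficients in a DGA}

We need one definition and a lemma before the proof of Theorem~\ref{t:MCS}.

\begin{definition}
A \textbf{half-disk} from strand $i$ to strand $j>i$ at $x_m$ is an immersed disk bounded by the vertical segment between these strands and by a path in the resolution of $D$. The path may have negative convex corners, and $x$ must have no local maximum on the disk away from the segment. Let $w_{ij}(x_m)\in\alg(D)$ be the sum of the signed words of all such half-disks, read counterclockwise from strand $i$.
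\end{definition}

\begin{lemma}
\label{l:Aform}
Let $\aug:\alg(D)\to B$ be a map of graded algebras preserving the $t_c$. The handleslides $h_{k,k+1}(-\aug(q))$ form an MCS if and only if $\aug$ is an augmentation. In that case the Morse complex at $x_m$ has $a_{ij}=\aug(w_{ij}(x_m))$. Thus A-form MCSs correspond bijectively to augmentations, naturally in $B$.
\end{lemma}

\begin{proof}
Write $w$ and $w'$ for the sums before and after a singularity, and let $i<k$ and $j>k+1$. We cut each disk along a vertical line just left of the singularity. Entries not mentioned below are unchanged, apart from renumbering.

At a left cusp, $w'_{k,k+1}=1$ and all other entries involving $k$ or $k+1$ vanish. Indeed, a half-disk passing around the outside of the cusp would have a second local maximum.

At a crossing $q$, a disk with its positive corner at $q$ is a half-disk from $k$ to $k+1$ with a tip added. So $\df q=w_{k,k+1}$. The boundary of a half-disk that meets $q$ either goes straight or turns at a negative quadrant. Therefore $w'_{k,k+1}=0$ and
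\begin{equation}
\label{e:crossing}
\begin{aligned}
w'_{ik}&=w_{i,k+1}+w_{ik}\,q, & w'_{i,k+1}&=w_{ik},\\
w'_{k+1,j}&=w_{kj}-(-1)^{|q|}q\,w_{k+1,j}, & w'_{kj}&=w_{k+1,j}.
\end{aligned}
\end{equation}

At a right cusp $q$ we have in the same way $\df q=t_q+w_{k,k+1}$. A half-disk from $i$ to $j$ either covers the loop, or has boundary running clockwise around it. In the second case it splits into half-disks from $i$ to $k$ and from $k+1$ to $j$, both ending just right of the crossing of the resolution. Keeping the old strand numbers, \eqref{e:crossing} gives
\begin{equation}
\label{e:cusp}
w'_{ij}=w_{ij}+(w_{i,k+1}+w_{ik}\,q)\,t_q^{-1}\,(w_{kj}+q\,w_{k+1,j}).
\end{equation}

Now run the procedure of Definition~\ref{d:MCS}, and assume that $a=\aug(w)$ so far. This clearly persists across a left cusp. At a generator $q$, put $b=\aug(q)$. Replacing $e_k$ by $e_k'=e_k-be_{k+1}$ changes only the entries
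\[
\begin{gathered}
a'_{k,k+1}=a_{k,k+1}-\df b,\qquad a'_{i,k+1}=a_{i,k+1}+a_{ik}b,\\
a'_{kj}=a_{kj}-(-1)^{|q|}b\,a_{k+1,j}.
\end{gathered}
\]
By the first formula, the requirement at $q$ holds if and only if $\aug(\df q)=\df\aug(q)$. Suppose it holds. At a crossing, interchanging $k$ and $k+1$ yields the image of \eqref{e:crossing} under $\aug$. At a right cusp, the relation $de'_k=0$ in the quotient reads $e_{k+1}=t_q^{-1}\sum_{j>k+1}a'_{kj}e_j$, which yields the image of \eqref{e:cusp}. The lemma follows by induction.
\end{proof}

By Lemma~\ref{l:Aform}, a homotopy is the same thing as an A-form MCS over $PB$. Two further facts are needed, and we prove them after deducing the theorem. Lemma~\ref{l:sweep} assigns to each MCS $\MCS$ an equivalent A-form MCS $\mathsf{A}(\MCS)$, naturally in the coefficient algebra. Lemma~\ref{l:path} shows that two MCSs are equivalent exactly when they are the two ends of an MCS over $PB$.

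\begin{proof}[Proof of Theorem~\ref{t:MCS}]
Let $\aug_{\MCS}$ be the augmentation corresponding to $\mathsf{A}(\MCS)$. The assignment $\MCS\mapsto\aug_{\MCS}$ is natural in $B$. It is surjective because $\mathsf{A}$ fixes A-form MCSs.

Suppose $\MCS\simeq\MCS'$. By Lemma~\ref{l:path} they are the ends of an MCS $\widetilde{\MCS}$ over $PB$. By naturality, $\aug_{\widetilde{\MCS}}$ is an augmentation to $PB$ with ends $\aug_{\MCS}$ and $\aug_{\MCS'}$. So these augmentations are homotopic.

Conversely, a homotopy from $\aug_{\MCS}$ to $\aug_{\MCS'}$ gives an A-form MCS over $PB$ with ends $\mathsf{A}(\MCS)$ and $\mathsf{A}(\MCS')$. Lemma~\ref{l:path} then gives $\MCS\simeq\mathsf{A}(\MCS)\simeq\mathsf{A}(\MCS')\simeq\MCS'$. It follows that homotopy is an equivalence relation and that $[\MCS]\mapsto[\aug_{\MCS}]$ is a bijection.
\end{proof}

\begin{lemma}
\label{l:sweep}
Each MCS $\MCS$ is equivalent to an A-form MCS $\mathsf{A}(\MCS)$, chosen so that $\mathsf{A}$ commutes with morphisms of coefficient algebras and fixes A-form MCSs.
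\end{lemma}

\begin{proof}
For $m=1,\dots,N-1$ in turn we perform a sequence of moves, called \textbf{step $m$}, that changes only $g_m$ and $g_{m+1}$. Consider the singularity numbered $m+1$. If it is a left cusp, step $m$ replaces $g_m$ by $1$. Otherwise it replaces $g_m$ by $h=h_{k,k+1}(b)$, where $b$ is the $(k,k+1)$ entry of $g_m$.

\textbf{Left cusp.} Factor $g_m$ into handleslides and pass them across the cusp by (M2).

\textbf{Crossing.} Write $g_m=ph$. Entries just above the diagonal add under multiplication, so $p_{k,k+1}=0$. Pass the factors $h_{ij}(p_{ij})$ of $p$ across the crossing by (M2).

\textbf{Right cusp.} Write $t$ for $t_c$. Let $e$ be the last basis before the cusp, and let $f$ be the basis we would have if $g_m$ were $h$. The vector $v=f_k-e_k$ lies in the span of the $e_j$ with $j>k+1$. Define $K(e_{k+1})=-t^{-1}v$, and $K(e_i)=0$ for $i\neq k+1$. Since $a_{k,k+1}=-t$,
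\[
\varphi_K(e_k)=e_k+K(de_k)=e_k+v=f_k.
\]
After one move (M4) we may therefore assume $e_k=f_k$.

Let $\lambda(u)$ denote the coefficient of $f_{k+1}$ when $u$ is written in the basis $f$. Then $\lambda(e_k)=0$, $\lambda(de_k)=-t$, and $\lambda(e_j)=0$ for $j>k+1$. Define a new $K$ by $K(e_i)=0$ for $i\geq k$ and
\[
K(e_i)=\kappa_ie_k,\qquad \kappa_i=(-1)^{\mu(i)-\mu(k+1)}\lambda(e_i)\,t^{-1}\qquad(i<k).
\]
Here $|\kappa_i|=\mu(i)-\mu(k+1)$, so $K$ has degree $1$. The map $\varphi_K$ fixes $e_j$ for $j\geq k$. Since $\lambda K=0$, for $i<k$ we have
\[
\lambda(\varphi_Ke_i)=\lambda(e_i)+\lambda(d(\kappa_ie_k))=\lambda(e_i)-(-1)^{|\kappa_i|}\kappa_it=0.
\]
After a second move (M4), we thus have $g_m=ph$, where row $k$ and column $k+1$ of $p$ are those of the identity. Every nontrivial factor $h_{ij}(p_{ij})$ has $i\neq k$ and $j\neq k+1$. Remove it by (M3) if $j=k$ or $i=k+1$, and pass it across the cusp by (M2) otherwise.

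All parameters used are given by formulas preserved by morphisms of coefficient algebras. They all vanish if $\MCS$ is already in A-form.
\end{proof}

\begin{lemma}
\label{l:path}
MCSs $\MCS$ and $\MCS'$ over $B$ are equivalent if and only if there is an MCS $\widetilde{\MCS}$ over $PB$ with $\ev_0\widetilde{\MCS}=\MCS$ and $\ev_1\widetilde{\MCS}=\MCS'$.
\end{lemma}

\begin{proof}
Suppose a sequence of moves (M2)--(M4) takes $\MCS$ to $\MCS'$. Apply the same sequence to $\iota\MCS$, replacing each parameter $b$, and each entry $b$ of a parameter $K$, by $(0,0,b)$. Under $\ev_0$ these moves do nothing, and under $\ev_1$ they are the given moves. The result is the required $\widetilde{\MCS}$.

For the converse, we show that every MCS $\widetilde{\MCS}=(g_1,\dots,g_{N-1})$ over $PB$ is equivalent to one with all entries in $\iota(B)$. The two ends of the latter are equal, so this suffices.

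Assume that $g_1,\dots,g_{m-1}$ have entries in $\iota(B)$. Then so does the matrix $(a_{ij})$ at $x_m$. If the next singularity is a left cusp, step $m$ of Lemma~\ref{l:sweep} makes $g_m=1$. Otherwise let $\beta=(b,h,b')$ be the $(k,k+1)$ entry of $g_m$. By \eqref{e:super}, $a_{k,k+1}+\df\beta$ equals $0$ or $-\iota(t_c)$. Hence $\df\beta\in\iota(B)$, so $b-b'=\df h$ and
\[
\beta-\iota(b')=(\df h,h,0)=\df(h,0,0).
\]
Apply (M4) with $K(e_k)=-(h,0,0)e_{k+1}$ and $K(e_i)=0$ for $i\neq k$. The $(k,k+1)$ entry of $\varphi_K$ is $-\df(h,0,0)$, so that of $g_m$ becomes $\iota(b')$. Step $m$ now replaces $g_m$ by $h_{k,k+1}(\iota(b'))$, which completes the induction.
\end{proof}

\subsection{Coefficients in a Ring Spectrum}

We return to the setting of Section~\ref{ss:GF}. Put a single base point, with symbol $t$, at the right-most cusp. \textbf{Attaching an $n$-cell} to a ring spectrum $A$ along a map $\Sigma^{n-1}\Sph\to A$ means forming the pushout of ring spectra
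\[
A\longleftarrow\mathrm{Free}(\Sigma^{n-1}\Sph)\longrightarrow\Sph,
\]
where the right-hand map sends the generator to $0$. A ring map out of this pushout is a ring map out of $A$ together with a null-homotopy of the image of the attaching map. The group ring $\Sph[t^{\pm1}]=\Sigma^\infty_+\Omega S^1$ satisfies $\Map(\Sph[t^{\pm1}],R)\simeq GL_1(R)$.

On a vertical line, an object of $\Sh(D;R)$ is a sequence
\[
0=F_{n+1}\to F_n\to\dots\to F_1,
\]
where $F_i$ lies just above strand $i$. A \textbf{framing} of an arc is an equivalence of its jump with $\Sigma^\mu R$. If strands $k$ and $k+1$ are framed, the connecting map $F_k/F_{k+1}\to\Sigma(F_{k+1}/F_{k+2})$ is a point
\[
\delta_k\in\Map(\Sigma^{\mu(k)-\mu(k+1)-1}\Sph,R).
\]
A Morse complex over a DGA gives such a framed sequence, with $F_i$ the span of $e_i,\dots,e_n$. In that case $\delta_k$ is $a_{k,k+1}$, up to a sign depending only on degrees. We absorb this sign into the definition of $\delta_k$.

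The pushout square at a crossing identifies the jumps along each of the two strands. At a cusp the connecting map is an equivalence, and we use it to identify the two jumps up to shift. We choose the sign so that compatible framings have $\delta_k=1$ at a left cusp and $\delta_k=-1$ at a right cusp. The shifted jumps then form a local system on $\Lambda$.

Let $\M(D;R)$ be the space of objects of $\Sh(D;R)$ with a framing of one chosen arc. Extension of scalars makes it a functor of $R$. The complement of the base point in $\Lambda$ is an interval. So framing one arc is equivalent to framing all arcs, with compatibility homotopies at every singularity but the last. In particular the choice of arc is immaterial.

Lemma~\ref{l:cells} below constructs a ring spectrum corepresenting $\M(D;-)$. Lemma~\ref{l:compare} computes its chains, and Lemma~\ref{l:invariance} shows that $\M(D;-)$ is an invariant.

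\begin{proof}[Proof of Theorem~\ref{t:GF}]
Let $\alg^{\Sph}(D)$ be the ring spectrum of Lemma~\ref{l:cells}. Part (1) is Lemma~\ref{l:compare}. Part (2) follows from Lemma~\ref{l:invariance} and the Yoneda lemma.

For (3), the homotopy classes of ring maps $\alg^{\Sph}(D)\to\Sph$ form the set $\pi_0\M(D;\Sph)$. Forgetting the framing maps this set onto the set of isomorphism classes in Proposition~\ref{p:CS}. Up to homotopy, the chosen arc of a given sheaf has two framings, and they differ by a sign. The automorphism $-1$ of the sheaf interchanges them. So forgetting the framing is also injective on components, and Proposition~\ref{p:CS} gives the bijection.
\end{proof}

\begin{lemma}
\label{l:cells}
There is a ring spectrum $\alg^{\Sph}(D)$, built from $\Sph[t^{\pm1}]$ by attaching a $|q|$-cell for each generator $q$, such that $\M(D;R)\simeq\Map(\alg^{\Sph}(D),R)$ naturally in $R$.
\end{lemma}

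\begin{proof}
For $m<N$, let $\M_m(R)$ be the space of sheaves of the same kind on the part of the plane to the left of $x_m$, with compatible framings of all arcs. Let $\M_0(R)$ be a point, and let $\M_N(R)=\M(D;R)$. Sheaves can be glued along vertical strips. So the fiber of $\M_{m+1}(R)\to\M_m(R)$ is the space of ways to extend the framed sequence $F$ at $x_m$ across the next singularity. We compute it in each case.

\textbf{Left cusp.} Let $X$ be the module of the region where the cusp appears. An extension of the sheaf is a factorization $X\to Y\to X$ of the identity. Such factorizations are equivalent to $R$-modules, by $Y\mapsto Y/X$. The space of modules together with an equivalence to $\Sigma^{\mu(k+1)}R$ is contractible, and compatibility determines the framing of the upper arc. So the fiber is contractible.

\textbf{Crossing.} An extension is a factorization $F_{k+2}\to Y\to F_k$ that forms a pushout square with $F_{k+2}\to F_{k+1}\to F_k$. The new framings are determined by compatibility. Factorizations of $F_{k+2}\to F_k$ are equivalent to modules over $F_k/F_{k+2}$, by $Y\mapsto Y/F_{k+2}$. The square is a pushout exactly when $Y/F_{k+2}\to F_k/F_{k+1}$ is an equivalence. So the fiber is the space of sections of $F_k/F_{k+2}\to F_k/F_{k+1}$, which is the space of null-homotopies of $\delta_k$.

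\textbf{Right cusp.} The sheaf extends if and only if $F_{k+2}\to F_k$ is an equivalence, that is, if and only if $\delta_k$ is invertible. The extension is then unique. At a cusp other than the last, compatibility of framings is a path from $\delta_k$ to $-1$, and such a path forces invertibility. So the fiber is the space of null-homotopies of $1+\delta_k$. At the last cusp there is only the condition that $\delta_k$ be invertible. Equivalently, the fiber is the space of pairs consisting of $t\in GL_1(R)$ and a null-homotopy of $t+\delta_k$.

These descriptions use only finite limits and colimits of modules, so they are natural in $R$. The functor $\M_0$ is corepresented by $\alg^{\Sph}_0=\Sph$. Suppose $\M_m$ is corepresented by $\alg^{\Sph}_m$. If the next singularity is a left cusp, put $\alg^{\Sph}_{m+1}=\alg^{\Sph}_m$. If it is a generator $q$, the universal object gives a map $\delta_k:\Sigma^{|q|-1}\Sph\to\alg^{\Sph}_m$. Attach a $|q|$-cell along $\delta_k$, $1+\delta_k$, or $t+\delta_k$, in the last case after forming the coproduct with $\Sph[t^{\pm1}]$. The result $\alg^{\Sph}_{m+1}$ corepresents $\M_{m+1}$.

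Put $\alg^{\Sph}(D)=\alg^{\Sph}_N$. Colimits commute, so $t$ could equally have been adjoined first.
\end{proof}

\begin{lemma}
\label{l:compare}
There is an equivalence of $\Z$-algebras $\Z\otimes\alg^{\Sph}(D)\simeq\alg(D)$.
\end{lemma}

\begin{proof}
The functor $\Z\otimes-$ preserves coproducts and cell attachments. For a cofibrant DGA $A$, attaching a cell along a cycle $w$ is modeled by freely adjoining a generator $q$ with $\df q=w$, and the result $A\langle q\rangle$ is again cofibrant.

For $m<N$, let $\alg_m\subset\alg(D)$ be the free algebra over $\Z$ on the generators to the left of $x_m$. By Lemma~\ref{l:Aform}, applied to the identity of $\alg(D)$, the matrix $(w_{ij}(x_m))$ defines a Morse complex $C_m$ over $\alg_m$. We prove by induction that there is an equivalence $\Z\otimes\alg^{\Sph}_m\simeq\alg_m$ carrying the universal framed sequence at $x_m$ to $C_m$.

At a left cusp, $C_{m+1}$ is an extension of $C_m$ with $\delta_k=1$, and this extension is unique.

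At a crossing $q$, the attaching map is $w_{k,k+1}=\df q$. Hence $\Z\otimes\alg^{\Sph}_{m+1}\simeq\alg_m\langle q\rangle=\alg_{m+1}$, and $q$ is the universal null-homotopy. The corresponding section of $F_k/F_{k+2}\to F_k/F_{k+1}$ is given by the cycle $e_k-qe_{k+1}$. The module of the new region is spanned by this vector and $F_{k+2}$, so the new framed sequence is $C_{m+1}$.

At a right cusp $q$ other than the last, the attaching map is $1+w_{k,k+1}=\df q$, so again $\Z\otimes\alg^{\Sph}_{m+1}\simeq\alg_{m+1}$. The new sequence is the old one with $F_k$ and $F_{k+1}$ omitted. Dividing by the acyclic submodule spanned by $e_k-qe_{k+1}$ and its differential gives a framed equivalence from this sequence to $C_{m+1}$.

For the last cusp, choose a cofibrant resolution $Q\to\Z[t^{\pm1}]$ concentrated in degrees $\geq0$, and a lift $\tilde t\in Q$ of $t$. Then $\Z\otimes\alg^{\Sph}(D)$ is modeled by
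\[
\widetilde{\alg}=(Q*\alg_{N-1})\langle q\rangle,\qquad \df q=\tilde t+w_{12}.
\]
A quasi-isomorphism of DGAs that are free as abelian groups remains one after a generator is adjoined. To see this, filter $A\langle q\rangle$ by the number of occurrences of $q$; the graded pieces are shifted tensor powers of $A$. Adjoining the generators of $D$ one at a time to $Q\to\Z[t^{\pm1}]$ shows that $\widetilde{\alg}\to\alg(D)$ is a quasi-isomorphism.
\end{proof}

\begin{lemma}
\label{l:invariance}
If $D$ and $D'$ are fronts of Legendrian isotopic knots, then $\M(D;R)\simeq\M(D';R)$ naturally in $R$.
\end{lemma}

\begin{proof}
A planar isotopy of fronts does not affect the definition of $\M$. Adding a constant to $\mu$ only shifts the sheaves. It remains to treat a Reidemeister move in a disk, and we frame an arc at a point outside the disk. Fix a sheaf near the boundary circle. It suffices to identify its spaces of extensions over the disk before and after the move.

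\textbf{Type I.} The boundary data are two maps $u,v:X\to Y$, one at each end of the strand. Without the kink, an extension is a homotopy $u\simeq v$. With the kink, the new region carries the pushout $W$ of $u$ and $v$. The remaining data are a map $W\to Y$ and homotopies from its two restrictions to the identity of $Y$. By the universal property of $W$, this is again a homotopy $u\simeq v$.

\textbf{Type II.} The boundary data are maps $X\to W\to X'\to Y$ and $u:X\to Y$, where $W$ lies between the branches of the cusp. Before the cusp is pushed across the strand, $X\to X'$ must be an equivalence, and an extension is a homotopy from the composite $X\to Y$ to $u$. Afterwards, the first crossing makes the new region the pushout $W'$ of $W\leftarrow X\to Y$. The remaining data are a retraction $W'\to Y$ and a commutative square on $W,X',W',Y$. By the universal property of $W'$, these again amount to a homotopy from the composite to $u$. Pasting the two squares shows that the second is a pushout exactly when $X\to X'$ is an equivalence.

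\textbf{Type III.} Consider cubes of modules $(X_I)_{I\subset\{1,2,3\}}$ all of whose faces are pushouts. One side of the move consists of the three faces containing $X_{\{2\}}$, and the other of the three faces containing $X_{\{1,3\}}$. They have the same boundary hexagon. Both the cube and the first diagram are determined, by taking pushouts, by the three maps $X_\emptyset\to X_{\{i\}}$. So restriction from cubes to the first diagram is an equivalence. Pushout squares of modules are the same as pullback squares, so the dual argument applies to the second diagram.

The other versions of these moves are reflections of the ones treated. A reflection either preserves the diagrams or reverses all arrows, and in the latter case the dual argument applies. All of these identifications commute with extension of scalars.
\end{proof}

\subsection{Corollaries}

Naturality in Theorem~\ref{t:MCS} implies that MCS classes recover the whole DGA.

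\begin{corollary}
Let $D$ and $D'$ be fronts of links, with the same $\rho$ and $T$. If their sets of MCS classes over $B$ are in bijection naturally in $B$, then $\alg(D)$ and $\alg(D')$ are homotopy equivalent.
\end{corollary}

\begin{proof}
By Theorem~\ref{t:MCS}, the classes of the two identity maps correspond to morphisms $\alg(D')\to\alg(D)$ and $\alg(D)\to\alg(D')$. Naturality shows that both composites are homotopic to the identity.
\end{proof}

From now on $\Lambda$ is a knot with rotation number $0$. An \textbf{integer augmentation} is a DGA map $\aug:\alg(D)\to\Z$, with either value $\aug(t)=\pm1$ allowed, and likewise for integer MCSs.

The cofibrant model $\widetilde{\alg}$ of Lemma~\ref{l:compare} has the same DGA maps to $\Z$ and to $P\Z$ as $\alg(D)$ does. This is because these targets vanish in positive degrees, so that maps from $Q$ factor through $H_0(Q)=\Z[t^{\pm1}]$. Also $P\Z$ is a path object for $\Z$, and its cycles of degree $0$ lie in $\iota(\Z)$. Hence $\pi_0\Map(\alg^{\Sph}(D),\Z)$ is the set of homotopy classes of integer augmentations. By Theorem~\ref{t:GF} and composition with $\Sph\to\Z$, each generating family \textbf{induces} such a class. Let $n(\aug)$ be the number of equivalence classes of generating families that induce the class of $\aug$.

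Let $I=\ker\aug$ and $L(\aug)=I/I^2$. This is a complex of free abelian groups, with one basis element for each generator and one, of degree $0$, for $t$. Dividing by the last basis element gives the usual complex for the \textbf{linearized contact homology} $\LCH_*(\aug)$. For an abelian group $G$, put
\[
H^k(\aug;G)=H^k\Hom(L(\aug),G).
\]
This is $\LCH^k(\aug;G)$ for $k\geq2$, and a quotient of it for $k=1$. Write $\pi_k^s=\pi_k\Sph$, which is finite for $k\geq1$.

\begin{corollary}
\label{c:count}
For every integer augmentation $\aug$,
\[
n(\aug)\ \leq\ \prod_{k\geq1}\bigl|H^k(\aug;\pi_k^s)\bigr|\ <\ \infty.
\]
If $\LCH^{k+1}(\aug;\pi^s_k)=0$ for all $k\geq1$, then $n(\aug)\geq1$.
\end{corollary}

\begin{proof}
For a chain complex $V$, lifts of $\aug$ to the trivial square-zero extension $\Z\oplus V$ are derivations. So the space of lifts is the space of maps from the indecomposables of $\widetilde{\alg}$ to $V$. The indecomposables of $Q$ have homology $\mathrm{Tor}^{\Z[t^{\pm1}]}_{j+1}(\Z,\Z)$ in degree $j\geq0$, which is $\Z$ for $j=0$ and zero otherwise. The indecomposables of $\widetilde{\alg}$ are therefore quasi-isomorphic to $L(\aug)$, and the space of lifts is $\Map(L(\aug),V)$.

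Let $X_k$ be the part of $\Map(\alg^{\Sph}(D),\tau_{\leq k}\Sph)$ lying over the component of $\aug$. For $k\geq1$, the ring spectrum $\tau_{\leq k}\Sph$ is a square-zero extension of $\tau_{\leq k-1}\Sph$ \cite[Corollary 7.4.1.28]{Lur}. Thus it is a pullback
\[
\tau_{\leq k}\Sph\simeq\tau_{\leq k-1}\Sph\times_{\Z\oplus\Sigma^{k+1}\pi_k^s}\Z.
\]
Each fiber of $X_k\to X_{k-1}$ is consequently a space of paths between two points of $\Map(L(\aug),\Sigma^{k+1}\pi_k^s)$. It is nonempty if $H^{k+1}(\aug;\pi^s_k)=0$. When it is nonempty, it has exactly $|H^k(\aug;\pi_k^s)|$ components.

Since $L(\aug)$ has finite rank, these numbers are finite, and the connectivity of the fibers tends to infinity with $k$. So $\pi_0(\lim X_k)=\pi_0X_k$ for large $k$. By Theorem~\ref{t:GF} this set has $n(\aug)$ elements. As $X_0$ is connected, both claims follow by induction on $k$.
\end{proof}

\begin{corollary}
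\label{c:unique}
If $\LCH_k(\aug;\Z)=0$ for all $k<0$, then $n(\aug)=1$. In particular, if $D$ has no crossing of negative degree, then the following sets are in bijection: equivalence classes of generating families for $\Lambda$, equivalence classes of integer MCSs on $D$, and integer augmentations of $\alg(D)$.
\end{corollary}

\begin{proof}
Let $p$ be a prime. Over $\Z/p$, the complex $\Hom_+(\aug,\aug)$ of \cite{NRSSZ} is the dual of $L(\aug)$, shifted up by one, plus a summand in degree $0$ spanned by the unit. Sabloff duality \cite{Sab}, in the form of \cite[Section 5]{NRSSZ}, states that $H^j\Hom_+(\aug,\aug)\cong\LCH_{1-j}(\aug;\Z/p)$. For $k\geq1$ we obtain
\[
H^k(\aug;\Z/p)\cong\LCH_{-k}(\aug;\Z/p),
\]
which vanishes by the hypothesis and the universal coefficient theorem. It follows that $H^k(\aug;G)=0$ for all $k\geq1$ and all finite $G$. Corollary~\ref{c:count} now gives $n(\aug)=1$.

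If no crossing has negative degree, the hypothesis holds for every $\aug$. Moreover, a homotopy to $\Z$ then vanishes on all generators, so homotopic augmentations are equal. The statement about MCSs is Theorem~\ref{t:MCS}.
\end{proof}

For example, the usual front of the right-handed trefoil has three crossings $q_1,q_2,q_3$ of degree $0$ and two right cusps $c_1,c_2$. Formula \eqref{e:crossing} gives
\[
\df c_1=1+q_1+q_3+q_1q_2q_3,\qquad \df c_2=t-q_1-q_3-q_3q_2q_1.
\]
Its classes of generating families therefore correspond to the integer solutions of $1+q_1+q_3+q_1q_2q_3=0$. There are infinitely many of these, whereas there are five MCS classes over $\Z/2$.

\begin{remark}
We do not know whether $n(\aug)$ can be $0$, that is, whether the obstructions in the proof of Corollary~\ref{c:count} ever prevent an integer augmentation of a knot from being induced by a generating family.
\end{remark}

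\end{document}
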